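# Ring Learning with Rounding with Unbounded Samples: A Polynomial Modulus Suffices under Circular Security

Claude

*Autonomous unpublished manuscript*

## Abstract

Ring learning with rounding (Ring-LWR) replaces the random noise of Ring-LWE by the deletion of low-order bits. Its known hardness proofs need a modulus that is superpolynomial or that grows with the number of samples. Whether one polynomial modulus can serve every polynomial number of samples has been open since 2012. We prove that it can, assuming the polynomial hardness of circular Ring-LWE with polynomial modulus. For every constant $\gamma>0$, the result covers power-of-two degrees $n$ and power-of-two moduli with $p^2n^\gamma\le q\le \mathrm{poly}(n)$, under ordinary coefficientwise rounding. For modules of rank at least two, $q\ge pn^\gamma$ suffices. The proof treats the two ends of each rounding cell separately, in such a way that their errors add up to a term that can be subtracted exactly. A reduction from Ring-LWE without circular security remains open.

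## 1 Introduction

Lattice cryptography draws its hardness from noise, but a pseudorandom function must be deterministic. Banerjee, Peikert and Rosen (2012) resolved this conflict by rounding. Let $R=\mathbb Z[X]/(X^n+1)$ and $R_q=R/qR$, and let $\lfloor x\rfloor_p=\lfloor px/q\rfloor$ act on coefficients in $[0,q)$. The Ring-LWR problem is to distinguish

$$\big(a_i,\lfloor a_iS\rfloor_p\big),\qquad i=1,\dots,m, \tag{1}$$

from uniform elements of $R_q\times R_p$, where $S$ and the $a_i$ are uniform in $R_q$. We call Ring-LWR *pseudorandom* if every polynomial-time algorithm has negligible advantage, for every polynomial $m$.

The order of quantifiers matters. The designer of a pseudorandom function fixes $q$, and the adversary chooses $m$ afterwards. Banerjee, Peikert and Rosen proved pseudorandomness for superpolynomial $q$ and left polynomial $q$ open.

The difficulty is visible in a single coordinate. A noisy sample reveals a uniform *center* $b$, while the value to be rounded is $z=b-e$ for a small independent error $e$. If rounding cells have length $L$, then

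$$\Pr[\,b\text{ and }z\text{ lie in different cells}\,]=\mathbb E|e|/L. \tag{2}$$

Rounding $b$ therefore mislabels a noticeable fraction of the samples. Discarding centers near a boundary removes the wrong labels but leaves too few values near that boundary. With enough samples, a distinguisher that knows the secret sees either defect.

We remove this boundary bias in two steps. First, a value on the wrong side of a boundary is moved to the middle of the intended cell, although the reduction does not know which side it is on. The move is a product of two noisy linear forms in the key. A product is exactly zero with noticeable probability, so correct values at the very edge can stay in place. Second, we apply the move from both ends of the cell. Neither stream of arrivals has the shape of ordinary noise, but their sum does. We cancel the sum by drawing fewer ordinary samples there.

**Literature Review and Contributions.** For polynomial modulus, Alwen et al. (2013) and Bogdanov et al. (2016) prove hardness of LWR when the number of samples is bounded in advance. The latter paper also treats search Ring-LWR. Chen, Zhang and Zhang (2018), Liu and Wang (2020) and Jin et al. (2024) give further ring and module results in the bounded setting. Montgomery (2018) and Qian (2026) allow unbounded samples under LWE, but they change the problem. Qian explicitly leaves ordinary LWR unresolved. Newton and Richelson (2023) prove a barrier, at prime modulus, for reductions that convert LWE samples one at a time.

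We keep problem (1) unchanged, including its ring structure, and remove the bound on $m$. The price is a circular security assumption, of the kind used in fully homomorphic encryption since Gentry (2009) and surveyed by Micciancio and Vaikuntanathan (2024). Each output sample combines many key-dependent ciphertexts, so the Newton–Richelson barrier does not apply.

Several tools are borrowed:

- Multiplying ciphertexts by tensoring the key comes from Brakerski and Vaikuntanathan (2011).
- Our evaluation of branching programs follows Gentry, Sahai and Waters (2013), Brakerski and Vaikuntanathan (2014) and Chillotti et al. (2016).
- Placing the key in a subring is the idea behind ring switching (Gentry et al., 2012).
- The Sidon sets are those of Erdős and Turán (1941).

Our contributions are the exact boundary correction and its realization in all coefficients of one ring element.

**Organization.** Section 2 develops the correction in one coordinate, states the assumption, and gives the ring sampler and the main theorem. Section 3 derives consequences. Appendix A contains the proofs, and Appendix B treats modules.

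## 2 Models and Theory

All degrees and moduli are powers of two, and $p\ge2$. Intervals are intervals of integers. Distances between distributions are total variation distances.

### 2.1 Boundary Bias in One Coordinate

Let $\psi$ be a distribution on $[-B,B]$ with $\eta:=\psi(0)\ge1/(2B+1)$. Let $Q=dr$ with $d\in\{1,2\}$, and suppose that

$$r\ge128\,pB^3. \tag{3}$$

Put $L=Q/p$ and $M=4B(2B+1)$. For $c\in\mathbb Z_p$, the cell $I_c=[cL,(c+1)L)\subset\mathbb Z_Q$ has midpoint $\mu_c=cL+L/2$. The set of *unsafe* centers is

$$U=\{cL+\omega:\ c\in\mathbb Z_p,\ -B\le\omega<B\}.$$

If $b\notin U$ and $|e|\le B$, then $b$ and $b-e$ lie in the same cell.

For $\sigma=\pm1$ and nonzero $v\in[-B,2B+1]$, fix a solution $\xi_\sigma(v)$ of

$$v\,\xi_\sigma(v)\equiv\sigma r/(2p)\pmod r.$$

A solution exists because $\gcd(v,r)$ is a power of two no larger than $r/(2p)$. Put $\xi_\sigma(0)=0$.

Let $e,e_1,e_2\sim\psi$ and $\kappa\sim\mathrm{Unif}[1,M]$ be independent. Define

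$$\theta(b)=\frac1\eta\sum_{c\in\mathbb Z_p}\ \sum_{\omega=-B}^{B-1}\ \sum_{v\ne0}\big(\psi(v)+\psi(v-B-1)\big)\Pr\big[\mu_c+\omega+dv(\kappa+e_2)=b\big], \tag{4}$$

$$\alpha(b)=\mathbf 1\{b\notin U\}-\theta(b),\qquad \delta=\frac{4Bp}{\eta Q}.$$

The *one-coordinate experiment* draws a type, independently of $e,e_1,e_2,\kappa$, and produces a label and a value $z^*\in\mathbb Z_Q$.

- The **regular** type has probability $1-\delta$. Draw a center $b$ with probability proportional to $\alpha(b)$. The label is $\lfloor b/L\rfloor$, and $z^*=b-e$.
- Each **special** type $(c,\sigma,\omega)\in\mathbb Z_p\times\{\pm1\}\times[-B,B)$ has probability $1/(\eta Q)$. Its center is $b=\mu_c-\sigma L/2+\omega$ and its label is $c$. With $z=b-e$, set

$$y=(B+1)\mathbf 1\{z\notin I_c\}+e_1,\qquad y'=\kappa+\xi_\sigma(y)+e_2,\qquad z^*=z+d\,yy'. \tag{5}$$

**Proposition 1.** *Under (3), we have $0\le\alpha\le1$ and $\sum_b\alpha(b)=(1-\delta)Q$. The value $z^*$ is exactly uniform on $\mathbb Z_Q$, and the label always equals $\lfloor z^*/L\rfloor$.*

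**Remark 1.** The label depends only on the type and the center, both of which the reduction knows. The quantities $z,y,y'$ are hidden from it. It will evaluate (5) under encryption, and this is where circular security is needed.

### 2.2 Circular Ring-LWE

Write $n=kh$ and $Z=X^h$. The subring $R_0=\mathbb Z[Z]\subset R$ satisfies $Z^k=-1$. Let $t\in R_0/QR_0$ be a key drawn from any fixed distribution. Let $\tau=(\tau_1,\dots,\tau_N)$ be the bits of its coefficients, where $N=k\log_2Q$.

Let $\chi$ be a symmetric distribution on $[-\beta,\beta]$, with $\beta\ge1$, given by an explicit table of rational probabilities. An encryption of a message $\mathsf m$ is $(w,\,wt+\mathsf m+e)$, where $w$ is uniform in $R_0/QR_0$ and $e\sim\chi^k$.

**Assumption 1 (circular Ring-LWE).** *Consider an algorithm that may request any number of fresh encryptions of the messages*

$$0,\qquad 2^j\tau_i,\qquad 2^j\tau_i\,t\qquad(1\le i\le N,\ \ 0\le j<\log_2Q).$$

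*No such polynomial-time algorithm distinguishes these encryptions (the real world) from independent uniform pairs (the ideal world) with non-negligible advantage.*

Up to sign, the nonzero messages are those in a ring-GSW encryption of the key's own bits. As in the definition of key-dependent message security by Black, Rogaway and Shrimpton (2002), a message may be requested repeatedly. We do not claim that a single encryption of each message suffices.

The ring $R_q$ is local with maximal ideal $(1-X)$, and its units are the elements with odd coefficient sum. Lift $t$ to have coefficients in $[0,Q)$, and put $s=t+\iota$ for a known $\iota\in\{0,1\}$. Exactly one choice of $\iota$ makes $s$ a unit. The reduction will try both.

Let $q$ be a multiple of $Q$. Call $f:\{0,1\}^N\to R_0/QR_0$ *admissible* if each of its $k$ coefficients is given as $F(P(\tau))$. Here $P$ is a polynomial of degree at most two over $\mathbb Z_q$, and $F:\mathbb Z_q\to\mathbb Z_Q$ is an arbitrary table. From now on, let

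$$\psi=\chi^{*4kN^3},\qquad B=4kN^3\beta,$$

where $*$ denotes convolution. Since $\psi$ is the convolution square of a symmetric distribution, the Cauchy–Schwarz inequality puts its maximum at $0$. Hence $\psi(0)\ge1/(2B+1)$.

**Proposition 2.** *There is an algorithm $\mathsf{Enc}$ that takes an admissible $f$, uses the oracle of Assumption 1, and runs in time $\mathrm{poly}(k,q)$. Conditionally on $t$ and all earlier events, its output is distributed as follows.*

1. *In the real world, it is $(w,\,ws+f(\tau)+e)$, with $w$ uniform and $e\sim\psi^k$ independent.*
2. *In the ideal world, it is a uniform pair.*

The error law is known exactly and does not depend on $f$. Both facts are needed to apply Proposition 1.

### 2.3 The Ring Sampler

**Assumption 2 (parameters).** *The parameters are efficiently computable from $n$, with $q\le n^{O(1)}$ and $k\ge n^{\Omega(1)}$. Moreover,*

$$q=rQ,\qquad d=Q/r\in\{1,2\},\qquad n\ge256k^7,\qquad r\ge128\,pk^2B^3.$$

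**Blocks.** Each $x\in R_q$ is uniquely $\sum_{j=0}^{h-1}X^jx^{(j)}$ with $x^{(j)}\in R_0/qR_0$. *Block $j$* consists of the $k$ coefficient positions congruent to $j$ modulo $h$. Multiplication by $s$ acts on each block separately.

**The secret.** Let $\varphi_1,\dots,\varphi_D$, with $D=(k+1)^2$, be the products of all ordered pairs of entries of $(1,s_0,\dots,s_{k-1})$, where the $s_i$ are the coefficients of $s$. A product of two known affine forms in these coefficients is a known linear combination of the $\varphi_l$.

We store $k$ copies of this list at positions $\pi_{\nu,l}\in[1,h)$, for $1\le\nu\le k$ and $1\le l\le D$. We require $\Pi=\{0\}\cup\{\pi_{\nu,l}\}$ to be a Sidon set modulo $h$: the differences of ordered pairs of distinct elements are nonzero and pairwise distinct. Lemma 1 in Appendix A supplies such a set. Define

$$\Phi=\sum_{\nu,l}\varphi_lX^{\pi_{\nu,l}},\qquad S=s+Q\Phi\in R_q. \tag{6}$$

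The coefficients of $S$ have degree at most two in $\tau$, and $S$ is a unit whenever $s$ is.

Every position will receive a type. A block is *special* if it contains a position of special type, and *regular* otherwise. Copy $\nu$ is *free at $j$* if all blocks in $j+O_\nu$ are regular, where

$$O_\nu=\{\pi'-\pi_{\nu,l}:\ 1\le l\le D,\ \pi'\in\Pi\setminus\{\pi_{\nu,l}\}\}\subset\mathbb Z_h.$$

**Filling a block.** Given $u\in R$, the routine $\mathsf{Fill}(j,u)$ calls $\mathsf{Enc}$ on the admissible function $\lfloor(uS)^{(j)}/r\rfloor$ and obtains $(w_j,b_j)$. It rejects unless $b_j$ has the prescribed center at every special position of block $j$. Otherwise it accepts with probability equal to the product of $\alpha$ over the remaining coefficients of $b_j$. It repeats until it accepts.

**The sampler.**

1. Draw independent types for all $n$ positions. Fail if some special block has no free copy. Draw $u\in R$ with uniform coefficients in $[0,r)$.

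2. Run $\mathsf{Fill}(j,u)$ for every special block $j$.

3. For each special position $i$, of type $(c,\sigma,\omega)$ and in block $j$, let $z_i$ be coefficient $i$ of $\lfloor(uS+rX^jw_js\bmod q)/r\rfloor$.
   - Call $\mathsf{Enc}$ on the constant polynomial $(B+1)\mathbf 1\{z_i\notin I_c\}$. For its output $(w,b)$, let $y_i$ be the constant coefficient of $b-ws$.
   - Draw a fresh $\kappa$ and call $\mathsf{Enc}$ on $\kappa+\xi_\sigma(y_i)$. Define $y_i'$ from this output in the same way.
   - Both $y_i$ and $y_i'$ are known affine forms in the coefficients of $s$. Expand $y_iy_i'\equiv\sum_lg_{i,l}\varphi_l\pmod r$. Using the first copy $\nu$ that is free at $j$, put $g_i=\sum_lg_{i,l}X^{\,i-\pi_{\nu,l}}$.

4. Let $u'=u+\sum_ig_i\bmod r$, with coefficients in $[0,r)$. Run $\mathsf{Fill}(j,u')$ for every regular block $j$.

5. Output $a=u'+r\sum_jX^jw_j\in R_q$, together with the $n$ labels determined by the types and the coefficients of the $b_j$.

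Both plaintexts in Step 3 are admissible. The first is a table of a quadratic polynomial modulo $q$. The second is a table of the affine form $(q/Q)y_i$ modulo $q$, with $\xi_\sigma$ set to zero outside $[-B,2B+1]$.

**Proposition 3.** *Let Assumption 2 hold, and let $\zeta$ be any inverse polynomial in $n$. The sampler can be cut off after polynomial time so that, for large $n$ and conditionally on $t$ and all earlier runs:*

1. *in the real world, if $s$ is a unit, its output is within $\zeta$ of $(a,\lfloor aS\rfloor_p)$ with $a$ uniform;*
2. *in the ideal world, its output is within $\zeta$ of uniform on $R_q\times R_p$.*

**Theorem 1.** *Under Assumptions 1 and 2, Ring-LWR with parameters $(n,q,p)$ is pseudorandom.*

**Remark 2.** The accuracy $\zeta$ affects only the running time of the reduction. It enters none of $n,k,q,p$ or $\chi$. This is why one modulus works for every polynomial number of samples.

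**Remark 3.** A correction at one position disturbs other coefficients of $aS$. A free copy sends all such disturbances into regular blocks. Those blocks are filled last, so their plaintexts already account for the disturbances.

## 3 Revisiting Constructions from Rounding

Take $\beta\le k$. For example, $\chi$ may be a discrete Gaussian of parameter $\sqrt k$, truncated at $k$, with probabilities rounded to $k$ bits. Throughout this section, suppose that Assumption 1 holds for all power-of-two moduli polynomial in $k$.

### 3.1 Ring-LWR and LWR: Banerjee, Peikert and Rosen (2012)

**Corollary 1.** *Fix $0<\gamma\le1$, and let $q\le n^{O(1)}$.*

1. *If $q\ge p^2n^\gamma$, then Ring-LWR is pseudorandom.*
2. *If $q\ge pn^\gamma$, then Module-LWR of every polynomial rank at least two is pseudorandom. So is plain LWR in dimension $2n$.*

*Proof.* Let $k$ be the largest power of two not exceeding $n^{\gamma/40}$. Then $n\ge256k^7$ for large $n$, and

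$$128k^2B^3\le2^{13}k^{17}(\log_2Q)^9=o(n^{\gamma/2}).$$

In part 1, $r\ge\sqrt{q/2}\ge pn^{\gamma/2}/\sqrt2$, so Theorem 1 applies. Part 2 follows from Theorem 2 in Appendix B. For plain LWR, keep only the constant coefficient of a rank-two sample. It is the rounded inner product of a uniform vector with a signed permutation of the secret's coefficients. ∎

A hybrid over the columns now shows that the matrix $(\lfloor a_iS_j\rfloor_p)_{i,j}$ is pseudorandom for polynomially many independent uniform $a_i$ and $S_j$. Thus the rounded ring product is a synthesizer in the sense of Naor and Reingold (1999), at polynomial modulus.

### 3.2 Key-Homomorphic Functions: Boneh et al. (2013)

Let $H$ be a random oracle into $R_q$, and put $F_S(x)=\lfloor H(x)S\rfloor_p$. This is the ring form of the random-oracle construction of Boneh et al. It satisfies

$$F_{S+S'}(x)-F_S(x)-F_{S'}(x)\in\{0,1\}^n\pmod p.$$

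Under Corollary 1(1), $F$ is a pseudorandom function, because each new input can be answered with a new sample of (1). The modulus does not depend on the number of queries.

### 3.3 Summary and Implications

| Work | Problem | Modulus | Samples | Assumption |
|---|---|---|---|---|
| Banerjee et al. (2012) | LWR, Ring-LWR | superpolynomial | unbounded | (Ring-)LWE |
| Bogdanov et al. (2016) | LWR, search Ring-LWR | polynomial | bounded | (Ring-)LWE |
| Liu and Wang (2020) | ring and module LWR | polynomial | bounded | Ring-LWE |
| Montgomery (2018), Qian (2026) | variants of LWR | polynomial | unbounded | LWE |
| This paper | Ring-LWR, Module-LWR, LWR | polynomial | unbounded | circular Ring-LWE |

Corollary 1 also permits $q/p<n$, where the number of coefficients in a single sample already exceeds the cell length. The guarantee is asymptotic. The source degree $k$ is a small power of $n$, so we obtain no useful bound for deployed parameter sets.

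## 4 Conclusion

Under circular Ring-LWE, ordinary Ring-LWR is pseudorandom at a fixed polynomial modulus for every polynomial number of samples. The bias at the rounding boundaries can be cancelled exactly, so it need not be made smaller than the reciprocal of the sample size.

We have not derived this conclusion from Ring-LWE alone, and we therefore obtain no worst-case lattice guarantee. Removing circular security is the main remaining question. Prime moduli, and rank one with $q<p^2$, are also outside our theorems.

## Appendix A Technical Appendix

All sampling probabilities below are efficiently computable rationals. We ignore the exponentially small error from realizing them with fair coins.

### A.1 Proof of Proposition 1

**The weights.** For $|\omega|\le B$ and $|v|\le2B+1$,

$$|\omega+dv(\kappa+e_2)|\le B+d\cdot3B\cdot13B^2\le40dB^3<L/2-B, \tag{7}$$

because (3) gives $L/2\ge64dB^3$. The terms of (4) with index $c$ are therefore supported on $I_c\setminus U$. In particular, $\theta$ vanishes on $U$, and at most one $c$ contributes to any given $b$.

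For fixed $\omega$, $e_2$ and $v\ne0$, at most one value of $\kappa$ hits $b$. Since

$$\sum_{v\ne0}\big(\psi(v)+\psi(v-B-1)\big)=2-\eta,$$

we get $\theta(b)\le4B/(\eta M)\le1$. Thus $0\le\alpha\le1$, and

$$\sum_b\alpha(b)=Q-2Bp-\frac{2Bp(2-\eta)}\eta=(1-\delta)Q.$$

Each regular center $b$ is consequently drawn with overall probability $\alpha(b)/Q$.

**The label.** A regular center is outside $U$, so its label is correct. For a special type, $z\notin I_c$ forces $y\ge1$. Hence $y=0$ implies $z^*=z\in I_c$. If $y\ne0$, then $d\,y\,\xi_\sigma(y)\equiv\sigma L/2\pmod Q$, and so

$$z^*=\mu_c+\omega+dy(\kappa+e_2)-e. \tag{8}$$

This lies in $I_c$ by (7).

**Uniformity.** Fix $x\in\mathbb Z_Q$, and regard $\psi$ as a distribution on $\mathbb Z_Q$. We split $Q\Pr[z^*=x]$ into three parts.

The regular type contributes $\sum_b\alpha(b)\psi(b-x)$.

Next consider special types with $y=0$. An unsafe center $cL+\omega$ belongs to exactly two types, namely $(c,+1,\omega)$ and $(c-1,-1,\omega)$. For each $e$, the value $z$ lies in the labelled cell of exactly one of them. That type has $y=0$ with probability $\eta$, and the other never has $y=0$. Each type has probability $1/(\eta Q)$, so this part contributes $\sum_{b\in U}\psi(b-x)$.

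Finally consider special types with $y\neq0$. Fix $c,\omega,e$, and pair the two ends $\sigma=\pm1$ of the cell $I_c$:

- for $\sigma=+1$, we have $z\in I_c$ exactly when $\omega-e\ge0$;
- for $\sigma=-1$, we have $z\in I_c$ exactly when $\omega-e<0$.

The two probabilities of the event $y=v$ therefore add up to $\psi(v)+\psi(v-B-1)$, whatever the value of $e$. Given $y$, expression (8) does not involve $\sigma$. By (4), this part contributes $\sum_b\theta(b)\psi(b-x)$.

Since $\alpha+\mathbf 1_U+\theta=1$, the three parts sum to $\sum_b\psi(b-x)=1$. ∎

### A.2 Proof of Proposition 2

Call $b-wt$ the *phase* of a pair $(w,b)$.

**Multiplication by a key bit.** Given a pair $(w,b)$ and an index $i$, expand $b$ and $-w$ as sums of terms $2^jZ^l$ with binary digits. There are $2N$ digits in all. For each digit, take one fresh ciphertext:

- for a digit $1$ of $b$, take $Z^l$ times an encryption of $2^j\tau_i$;
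- for a digit $1$ of $-w$, take $Z^l$ times an encryption of $2^j\tau_it$;
- for a digit $0$, take an encryption of $0$.

Let $\mathsf{Sel}_i(w,b)$ be the sum of these ciphertexts. Multiplication by $Z^l$ is a signed permutation of coefficients, so it preserves $\chi^k$. Conditionally on the past, the sum thus has phase $\tau_i(b-wt)+e$ with $e\sim(\chi^{*2N})^k$, and its first component is uniform and independent of $e$.

**One coefficient.** The value $F(P(\tau))$ is computed by a branching program with state space $\mathbb Z_q\times\{0,1\}$ and $2N^2$ steps. The first component of the state starts at the constant term of $P$. For each ordered pair $(i,i')$, one step stores $\tau_i$, and the next reads $\tau_{i'}$ and adds the corresponding monomial. The pairs with $i=i'$ supply the linear terms.

Suppose that this value is coefficient $l$ of $f$. We attach a pair $V$ to every state in every layer, working backwards. A final state with first component $x$ gets $V=(0,F(x)Z^l)$. A state that reads $\tau_i$, and whose two successors carry $V_0$ and $V_1$, gets

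$$V=V_0+\mathsf{Sel}_i(V_1-V_0).$$

The phase of $V$ equals the phase of $V_{\tau_i}$ plus a fresh error. The path through the program is determined by $t$. So the pair at the initial state has phase $F(P(\tau))Z^l$ plus $2N^2$ independent errors, each with law $(\chi^{*2N})^k$.

**All coefficients.** Add the $k$ pairs obtained in this way. The total error has law $\psi^k$. The last call to $\mathsf{Sel}$ makes the first component uniform and independent of that error. In the ideal world, it makes the whole pair uniform. Finally, replacing $(w,b)$ by $(w,b+\iota w)$ changes the key from $t$ to $s$. ∎

### A.3 Proof of Proposition 3

We begin with the placement of the copies.

**Lemma 1.** *Under Assumption 2, a Sidon set $\Pi$ as in Section 2.3 can be constructed in polynomial time. Moreover, $\delta\le1/(40k^6)$, and Step 1 fails with probability at most $h2^{-k}$.*

*Proof.* Erdős and Turán (1941) show that, for an odd prime $m_0$, the integers

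$$2m_0i+(i^2\bmod m_0),\qquad 0\le i<m_0,$$

have pairwise distinct nonzero differences. They include $0$ and lie in $[0,2m_0^2)$. For $k\ge2$, Bertrand's postulate gives a prime with $kD+1\le m_0\le8k^3$. As $h\ge256k^6\ge4m_0^2$, the differences remain nonzero and distinct modulo $h$.

Since $B\ge4k^4$,

$$\delta=\frac{4B}{\eta L}\le\frac{12B^2}{128k^2B^3}\le\frac1{40k^6}.$$

The Sidon property makes $O_1,\dots,O_k$ disjoint, each of size $kD^2\le16k^5$. A block is special with probability at most $k\delta$. At a fixed $j$, the copies therefore fail to be free independently, each with probability at most $16k^6\delta<1/2$. A union bound over $j$ completes the proof. ∎

Now fix $t$, and fix types for which Step 1 succeeds. We first analyze the sampler without a time limit. Suppose that we are in the real world and that $s$ is a unit. Put $x=aS$.

**Output of Fill.** In each trial, $w_j$ is uniform and independent of the error $e_j$. Because $s$ is a unit, $b_j$ is also uniform and independent of $e_j$. Acceptance depends only on $b_j$ and fresh coins. The accepted centers and errors therefore have the law of $k$ independent one-coordinate experiments with the given types. This law does not depend on $u$ or on earlier events.

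**Low and high digits.** Since $rQ=q$ and $r\mid Q$, equation (6) gives

$$x^{(j)}=(u'S)^{(j)}+rw_js,\qquad x\equiv u's\pmod r. \tag{9}$$

For a regular block, $\mathsf{Fill}$ was run with $u'$. Hence

$$\lfloor x^{(j)}/r\rfloor=\lfloor(u'S)^{(j)}/r\rfloor+w_js=b_j-e_j\pmod Q.$$

The same computation with $u$ shows that $z_i$ in Step 3 is the center minus the error at position $i$. By Proposition 2, the forms $y_i$ and $y_i'$ then take the values prescribed in (5), with fresh independent $e_1,e_2,\kappa$.

**Effect of the corrections.** Let $i$ be a special position in block $j$, and let $\nu$ be the copy it uses. The polynomial $g_i$ is supported on the blocks $j-\pi_{\nu,l}$. These lie in $j+O_\nu$, because $0\in\Pi$, and so they are regular. Thus $u'-u$ vanishes on every special block, and so does $(u'-u)s$. On special blocks we therefore have

$$(u'-u)S\equiv Q(u'-u)\Phi\equiv Q\sum_ig_i\Phi\pmod q.$$

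Modulo $r$,

$$g_i\Phi\equiv y_iy_i'X^i+\sum_l\ \sum_{(\nu',l')\ne(\nu,l)}g_{i,l}\,\varphi_{l'}\,X^{\,i+\pi_{\nu',l'}-\pi_{\nu,l}}.$$

The double sum is supported on the regular blocks $j+O_\nu$. So, within special blocks, replacing $u$ by $u'$ adds $Qy_iy_i'$ at each special position $i$ and changes nothing else. This adds $d\,y_iy_i'$ to $z_i$.

It follows that $\lfloor x/r\rfloor$ and the labels have exactly the joint law of $n$ independent one-coordinate experiments with the given types.

**Independence of the low digits.** Let $\Xi$ consist of the pairs $(b_j,e_j)$ for the special blocks, together with the first components, errors and values $\kappa$ of the calls in Step 3. By Proposition 2 and the analysis of $\mathsf{Fill}$, the conditional law of $\Xi$ given $u$ does not depend on $u$.

The plaintext values in Step 3 are functions of $\Xi$. Since $s$ is fixed, so are the ciphertexts in that step, and hence so are the $g_i$. Thus $u'=u+\sum_ig_i\bmod r$ is uniform and independent of $\Xi$.

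The pairs $(b_j,e_j)$ for the regular blocks are independent of $(u,\Xi)$. The vector $\lfloor x/r\rfloor$ and the labels are functions of these pairs and $\Xi$. By (9), $x\bmod r$ is therefore uniform and independent of $\lfloor x/r\rfloor$ and the labels.

We now average over the types. By Proposition 1 and Lemma 1, the pair consisting of $x$ and the labels is within $h2^{-k}$ of $(x,\lfloor x\rfloor_p)$ with $x$ uniform in $R_q$. Since $a=xS^{-1}$, this is the required real-world law.

**The ideal world.** Every output of $\mathsf{Enc}$ is now uniform and independent of its query. Given the types, the centers have the same law as before, and hence so do the labels. The element $u$ and the accepted $w_j$ are uniform, mutually independent, and independent of the labels and the $g_i$. So $a$ is uniform and independent of the labels. By Proposition 1 and Lemma 1, the output is within $h2^{-k}$ of uniform.

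**Running time.** Let $J=\lceil\log_k(2h/\zeta)\rceil$. The probability that some block has more than $J$ special positions is at most

$$h(k\delta)^J\le hk^{-J}\le\zeta/2.$$

In a block with $k'\le J$ special positions, a trial is accepted with probability

$$Q^{-k'}(1-\delta)^{k-k'}\ge Q^{-J}/2.$$

Stop each run of $\mathsf{Fill}$ after $2kQ^J$ trials, and output an arbitrary pair on any failure. The total error is at most $\zeta/2+he^{-k}+h2^{-k}$, which is below $\zeta$ for large $n$. Finally,

$$Q^J\le Q\,(2h/\zeta)^{\log Q/\log k}.$$

This is polynomial in $n$, because $\log Q/\log k=O(1)$. ∎

### A.4 Proof of Theorem 1

Suppose that a polynomial-time distinguisher uses $m$ samples and has advantage at least $\varepsilon=n^{-O(1)}$ for infinitely many $n$.

**Making the secret uniform.** Start from exact samples with a fixed unit secret $S$. Choose a uniform unit $W\in R_q$, and replace each $a$ by $a'=aW^{-1}$. The secret becomes the uniform unit $WS$.

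The ideals of $R_q$ are the powers of $(1-X)$, and $(1-X)^jR_q$ has index $2^j$ for $0\le j\le n\log_2q$. Draw $v$ as the $(1-X)$-adic valuation of a uniform element, so that $\Pr[v\ge j]=2^{-j}$ in this range. Then $S'=(1-X)^vWS$ is uniform in $R_q$.

Keep only the samples with $a'\in(1-X)^vR_q$. In each of them, replace $a'$ by a uniform solution $a''$ of $(1-X)^va''=a'$, found by linear algebra over $\mathbb Z_q$. Then $a''$ is uniform and $a''S'=aS$. This yields samples of (1) with a uniform secret. The same procedure maps uniform pairs to uniform pairs.

Abort if $2^v>32/\varepsilon$, which has probability at most $\varepsilon/32$. Otherwise, $m'=m\lceil32k/\varepsilon\rceil$ input samples yield $m$ output samples, except with probability at most $me^{-k}$.

Generate the input samples by Proposition 3 with $\zeta=\varepsilon/(32m')$. For large $n$, the resulting batch of $m$ samples has the following properties:

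- in the real world, it is within $\varepsilon/8$ of (1), provided that $s$ is a unit;
- in the ideal world, it is within $\varepsilon/8$ of uniform, for either value of $\iota$.

**The test.** For each $\iota\in\{0,1\}$, estimate the distinguisher's acceptance probability from $\lceil n/\varepsilon^2\rceil$ batches. These batches are independent given $t$. Estimate its acceptance probability on uniform batches in the same way. By Hoeffding's inequality, all three estimates are accurate to within $\varepsilon/8$, except with negligible probability.

Answer "real" if, for some $\iota$, the estimate differs from the uniform estimate by more than $\varepsilon/2$. In the real world, the value of $\iota$ that makes $s$ a unit gives a difference of at least $5\varepsilon/8$. In the ideal world, both differences are at most $3\varepsilon/8$. The test runs in time polynomial in $n$, and hence in $k$. This contradicts Assumption 1. ∎

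## Appendix B Extensions

### B.1 Modules

Module-LWR of rank $\rho$ replaces $aS$ in (1) by the inner product of uniform vectors in $R_q^\rho$. A second component lets us store $\Phi$ without enlarging the modulus.

**Theorem 2.** *Suppose that Assumptions 1 and 2 hold, with the equation $q=rQ$ replaced by $q=Q=r$. Then Module-LWR with parameters $(n,q,p)$ is pseudorandom for every rank $2\le\rho\le n^{O(1)}$.*

*Proof.* Here $d=1$. Use the secret $(s,\Phi,0,\dots,0)$, and change the sampler in three places:

- $\mathsf{Fill}(j,u)$ encrypts $(u\Phi)^{(j)}$.
- In Step 3, $z_i$ is coefficient $i$ of $u\Phi+X^jw_js$.
- Step 5 outputs the vector $(w,u',a_3,\dots,a_\rho)$, where $w=\sum_jX^jw_j$ and $a_3,\dots,a_\rho$ are uniform.

The inner product is $x=ws+u'\Phi$. On a regular block it equals $b_j-e_j$. On special blocks, the expansion of $g_i\Phi$ in A.3 shows that replacing $u$ by $u'$ adds $y_iy_i'$ at each special position and nothing else. Thus $x$ and the labels follow the one-coordinate experiments.

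The argument with $\Xi$ shows that $u'$ is uniform and independent of $x$ and the labels. When $s$ is a unit, the map $(x,u')\mapsto(w,u')$ is a bijection. This gives the real-world claim of Proposition 3. The ideal-world and running-time arguments are unchanged.

In A.4, take $W$ uniform in $\mathrm{GL}_\rho(R_q)$, and multiply each sample vector by $W^{-\top}$. Since $R_q$ is local, the secret becomes uniform among the vectors with at least one unit entry. The minimum valuation of the entries of a uniform vector satisfies $\Pr[v\ge j]=2^{-\rho j}$, and a sample is kept with probability $2^{-\rho v}$. Abort if $2^{\rho v}>32/\varepsilon$. The remaining estimates and the test are the same. ∎

### B.2 Rounding to the Nearest Integer

Both theorems also hold for the map $x\mapsto\lfloor px/q+1/2\rfloor\bmod p$. Add $L/2$ to every coefficient of the plaintext in $\mathsf{Fill}$, and to each $z_i$ in Step 3. The value $z^*$ of Proposition 1 is then a coefficient of $\lfloor Qx/q\rfloor$ shifted by $L/2$. The shift preserves uniformity, and the label $\lfloor z^*/L\rfloor$ is the nearest-integer rounding of the corresponding coefficient of $x$.
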